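\documentclass[a4paper,leqno]{article}
\usepackage[a4paper,centering,vscale=0.77,hscale=0.77]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\tB}{\widetilde B}
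\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Unique ergodicity and exponential mixing for the 2D Navier--Stokes equations with highly degenerate multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional Navier--Stokes equations on the torus, driven by a noise that may act on as few as four Fourier modes, with amplitudes that are Lipschitz functions of the solution. We prove that there is at most one invariant measure, whatever the viscosity $\nu$ and the size of the noise. If the noise grows at most like $\tilde K\|u\|_{L^2}$ with $\tilde K^2<2\nu\lambda_1$, the invariant measure exists and attracts the law of every solution exponentially fast. Above this threshold an invariant measure need not exist. This extends the Hairer--Mattingly theorem to multiplicative noise. The coefficients need not be differentiable and no Malliavin calculus is used. Instead we run finitely many nudged equations at once and choose one of them after the trajectory has been observed.
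\end{abstract}

\noindent\textbf{Keywords:} stochastic Navier--Stokes equations, multiplicative noise, hypoellipticity, invariant measure, generalized coupling, exponential mixing.\\
\textbf{MSC:} 35Q30, 35R60, 37A25, 60H15, 93B07.

\tableofcontents

\section{Introduction}

The ergodic theory of the two-dimensional stochastic Navier--Stokes equations is well developed for additive noise. Uniqueness of the invariant measure was first proved when all modes are forced \cite{FM}, and then in the effectively elliptic setting, where a finite but viscosity-dependent number of modes is forced; see \cite{EMS,BKL,KSbook}. Hairer and Mattingly \cite{HM06,HM08,HM11} showed that on the torus four modes give uniqueness and exponential mixing at every viscosity. In this hypoelliptic setting the randomness reaches the unstable directions only through the nonlinearity.

For noise that depends nonlinearly on the solution, the ergodic results known to us all require the unstable modes to be forced directly. Odasso \cite{Od} and Dong and Peng \cite{DP} proved exponential mixing for a bounded Lipschitz coefficient whose range contains sufficiently many modes. Ferrario and Zanella \cite{FZ} used the generalized couplings of \cite{GMR,KuS} to treat unbounded coefficients in a bounded domain, again with a number of forced modes that depends on the viscosity $\nu$, on the force and on the noise. Suppose that the coefficient grows linearly with slope $\tilde K$, and let $\lambda_1$ be the first Stokes eigenvalue. They obtain existence of an invariant measure if $\tilde K^2<2\nu\lambda_1$, uniqueness if $3\tilde K^2<2\nu\lambda_1$, and convergence without a rate if $11\tilde K^2<2\nu\lambda_1$. A polynomial rate for unbounded coefficients is predicted in \cite[Remark 3.7]{Od} and \cite[Section 6]{FZ}. For smooth multiplicative noise under a H\"ormander condition, Gerasimovi\v cs and Hairer \cite{GH} proved non-degeneracy of the Malliavin matrix, with applications to densities of finite-dimensional projections.

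Three questions arise. Can the number of forced modes be fixed independently of the data? Does uniqueness need any condition on the viscosity? What is the rate of convergence? We answer them for the system
\begin{equation}\label{NS0}
\begin{cases}
\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla p=f+G(u)\,\partial_tW,\\
\nabla\cdot u=0,\qquad u(0)=u_0,
\end{cases}
\end{equation}
on the torus. The model case is a noise acting on the four modes of \cite{HM06} through an invertible $4\times4$ matrix that is Lipschitz in $u$. We show that there is at most one invariant measure for every $\nu>0$. Under the condition $\tilde K^2<2\nu\lambda_1$ alone the convergence is exponential, and the constant in this condition is optimal. We allow more general noises too: the range of $G(u)$ must always contain the four modes, but it has to be a fixed finite set of modes only for $u$ in some small ball.

Our overall scheme is the one used by Lin, Liu and Lu \cite{LLL} for the primitive equations with degenerate \emph{additive} noise. They control the linearized equation to accuracy $\delta$ at a cost polynomial in $1/\delta$, deduce a coupling that improves a distance $\eps$ to $\eps^{1+\theta}$, and conclude by a weak Harris argument \cite{HMS} in a logarithmic distance. Other uses of linearized control for mixing are in \cite{KNS,LX}. The first two steps of \cite{LLL} are Gaussian: they rely on Brownian signatures and on an anticipating transformation of the Wiener path. With a Lipschitz coefficient the forced modes are not Gaussian, and the solution need not be a differentiable, or even continuous, function of the Wiener path. We replace both steps.

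First, we prove the control estimate along any path whose forced modes form a uniformly elliptic It\^o process. The tool is a deterministic lemma of Norris type, in the spirit of \cite{HP}. It reaches brackets of length $n$ at cost $e^{Cn^2}$, yet it needs only second order information on the path, and only on half of the scales.

Second, the control anticipates the noise, so it cannot be inserted into the It\^o equation. We take a finite net of deterministic controls and solve one nudged equation for each of them. Girsanov's theorem applies to every one of these equations. At the final time we select one at random, with Gibbs weights that favour a small residual. Such weights change very little when the trajectory is perturbed; this is the idea of the exponential mechanism of McSherry and Talwar \cite{MT} in differential privacy. As a result the selected solution has almost the correct law.

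Finally, the coupling converges doubly exponentially fast. We use this to prove uniqueness with no Lyapunov function and no moment bound on the invariant measures, which removes the condition on the viscosity.

The paper is organized as follows. Section \ref{sec:setting} contains the assumptions and the main results, including a companion theorem for bounded domains. Section \ref{sec:wp} collects facts on well posedness and irreducibility. The control estimate is proved in Section \ref{sec:control}. In Section \ref{sec:erg} we construct the coupling and prove the main results, and Section \ref{sec:final} discusses their limits. Appendix \ref{app:A} contains the a priori estimates and Appendix \ref{app:B} the proof of irreducibility.

\section{Setting and main results}\label{sec:setting}

Let $D=\R^2/(2\pi\mathbb Z)^2$. Let $H$ be the space of divergence-free fields in $L^2(D;\R^2)$ with zero mean, with norm $|\cdot|$ and inner product $\langle\cdot,\cdot\rangle$. We write $A$ for the Stokes operator, $\|u\|_{H^s}=|A^{s/2}u|$, $V=H^1$ and $V^*=H^{-1}$. Put $\mathbb Z^2_*=\mathbb Z^2\setminus\{0\}$ and $k^\perp=(-k_2,k_1)$. We use the real orthonormal basis $(e_k)_{k\in\mathbb Z^2_*}$ of $H$ in which $e_k,e_{-k}$ are multiples of $k^\perp\cos(k\cdot x)$ and $k^\perp\sin(k\cdot x)$. Thus $Ae_k=|k|^2e_k$ and $\lambda_1=1$. For finite $Z\subset\mathbb Z^2_*$, we let $\Pi_Z$ be the orthogonal projection onto $H_Z=\operatorname{span}\{e_k:k\in Z\}$. The supremum in time of $|\cdot|$ is denoted by $\|\cdot\|_\infty$. The positive constants $c,C$ may change from line to line.

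Let $B(u,v)$ be the Leray projection of $(u\cdot\nabla)v$, and let $\tB(u,v)=B(u,v)+B(v,u)$. We shall use
\begin{equation}\label{B}
\langle B(u,v),v\rangle=0,\qquad \|B(u,v)\|_{V^*}\le\|u\|_{L^4}\|v\|_{L^4},\qquad \|u\|_{L^4}^2\le C|u|\,\|u\|_V,
\end{equation}
and, on the torus, $\langle B(u,u),Au\rangle=0$ and $B(e_k,e_k)=0$.

Let $Z_0=-Z_0$ be a finite subset of $\mathbb Z^2_*$. A pair $(k,l)\in\mathbb Z^2_*\times Z_0$ is \emph{admissible} if $k^\perp\cdot l\ne0$ and $|k|\ne|l|$. Set
\[
Z_{n+1}=Z_n\cup\{k+l:\ k\in Z_n,\ (k,l)\text{ admissible}\}.
\]
We call $Z_0$ \emph{saturating} if $\bigcup_nZ_n=\mathbb Z^2_*$. By \cite[Section 4]{HM06} this holds when $Z_0$ generates $\mathbb Z^2$ and contains two vectors of different lengths. An example is $Z_0=\{\pm(1,0),\pm(1,1)\}$.

Let $W$ be a cylindrical Wiener process on a separable Hilbert space $U$, defined on a filtered probability space satisfying the usual conditions. We write $\|\cdot\|_{HS}$ for the norm of the Hilbert--Schmidt class $L_{HS}(U,H)$.

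\begin{assumption}\label{ass}
The following conditions will be used.
\begin{itemize}
\item[\textbf{(G1)}] The map $G:H\to L_{HS}(U,H)$ is Lipschitz, with constant $L_G$.
\item[\textbf{(G2)}] $\|G(u)\|_{HS}\le K_0+\tilde K|u|$ for all $u\in H$.
\item[\textbf{(G3)}] There are a saturating set $Z_0$ and a measurable, locally bounded map $g:H\to L(H,U)$ such that $G(u)g(u)=\Pi_{Z_0}$ for all $u\in H$.
\item[\textbf{(G4)}] There are a non-empty open set $\cO\subset H$ and a finite set $Z\supset Z_0$ such that $\operatorname{Im}G(u)=H_Z$ for all $u\in\cO$.
\item[\textbf{(F)}] $f\in H$ is independent of time and $\|f\|_{H^s}\le e^{C(1+s^2)}$ for all $s\ge0$.
\end{itemize}
\end{assumption}

\begin{remark}
Condition (G2) follows from (G1) with $\tilde K=L_G$; it serves to name the slope $\tilde K$, which may be much smaller. If $G$ is bounded or grows sublinearly, $\tilde K$ can be taken arbitrarily small. Condition (F) holds for every analytic or Gevrey force.
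\end{remark}

\begin{example}
Let $Z_0$ be saturating and let the $\beta_k$ be independent Brownian motions. The following noises satisfy (G1)--(G4).
\begin{itemize}
\item $\sum_{k,l\in Z_0}\sigma_{kl}(u)e_k\dd\beta_l$, where the matrix $\sigma(u)$ is Lipschitz in $u$ and invertible for each $u$.
\item $\sum_{|k|\le N}\phi_k(u)e_k\dd\beta_k$, where the $\phi_k$ are Lipschitz and those with $k\in Z_0$ are present and never vanish. Here (G4) holds near any point at which the number of non-zero $\phi_k$ is maximal.
\item Either of these plus $G_1(u)\dd W_1$, where $W_1$ is an independent cylindrical Wiener process and $G_1$ is any Lipschitz coefficient that vanishes on some ball.
\end{itemize}
\end{example}

The abstract form of \eqref{NS0} is
\begin{equation}\label{NS}
\mathrm du+[\nu Au+B(u,u)]\dd t=f\dd t+G(u)\dd W,\qquad u(0)=u_0\in H.
\end{equation}
We denote its solution by $u(t;u_0)$, the law of $u(t;u_0)$ by $P_t(u_0,\cdot)$, and the Markov semigroup by $P_t$. Invariant measures are always probability measures. We put $\|\mu-\mu'\|_*=\sup_\varphi|\mu(\varphi)-\mu'(\varphi)|$, where $\varphi:H\to\R$ ranges over the functions with $\sup|\varphi|+\operatorname{Lip}\varphi\le1$.

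\begin{theorem}\label{main}
Let $\nu>0$ and let Assumption \ref{ass} hold.
\begin{itemize}
\item[a)] Equation \eqref{NS} has at most one invariant measure.
\item[b)] If $\tilde K^2<2\nu\lambda_1$, then an invariant measure $\mu$ exists, and there are $C,\gamma>0$ such that
\[
\|P_t(u_0,\cdot)-\mu\|_*\le C(1+|u_0|)\,e^{-\gamma t}\qquad\text{for all }u_0\in H,\ t\ge0.
\]
\end{itemize}
\end{theorem}

The constant in b) cannot be improved.

\begin{proposition}\label{sharp}
If $\tilde K^2>2\nu\lambda_1$, there is a coefficient $G$ satisfying {\rm(G1)--(G4)} with this $\tilde K$ for which \eqref{NS}, with $f=0$, has no invariant measure.
\end{proposition}

The last part of the proof also applies with no-slip boundary conditions, when all modes are forced. This covers the linear growth example of \cite[Section 2]{FZ}, in which the $n$-th Stokes mode has amplitude $(1+|u|^2)^{1/2}/(n+1)$.

\begin{theorem}\label{domain}
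Consider \eqref{NS} in a smooth bounded planar domain with Dirichlet boundary conditions, with the usual spaces $H,V$ and with $f\in V^*$. Let $\lambda_1\le\lambda_2\le\dots$ be the Stokes eigenvalues and $\Pi_N$ the projection onto the first $N$ eigenfunctions. Assume {\rm(G1)} and {\rm(G2)}. Assume also that for every $N$ there is a measurable $g_N:H\to L(H,U)$ with $G(u)g_N(u)=\Pi_N$ and $\|g_N(u)\|\le Ce^{C\lambda_N}$ for all $u$. Then statements a) and b) of Theorem \ref{main} hold.
\end{theorem}

\section{Well posedness and irreducibility}\label{sec:wp}

The following facts are classical, on the torus and in a bounded domain; see \cite{FG} and \cite[Sections 3--5]{FZ}. Under (G1), equation \eqref{NS} has a pathwise unique strong solution with paths in
\[
\cX_t=C([0,t];H)\cap L^2(0,t;V)\qquad\text{for every }t>0.
\]
It is unique in law, it defines a Feller process, and $\E\|u\|^2_{\cX_t}\le C_t(1+|u_0|^2)$. Existence and uniqueness persist if we add a \emph{nudging} drift $\lambda\Pi(w(t)-u(t))$, where $\Pi$ projects onto finitely many modes and $w$ is continuous and adapted. This drift may be switched off at a stopping time.

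We use Girsanov's theorem in the following form; see \cite[Appendix A]{BKS}. Let $v$ solve \eqref{NS} on $[0,T]$ with an additional drift $G(v(t))b(t)$, where $b$ is progressively measurable. If $\int_0^T\|b\|_U^2\dd t$ is bounded, then
\begin{equation}\label{girs}
\E[\cE\,\Phi(v)]=\E\,\Phi\big(u(\cdot\,;v(0))\big),\qquad \cE=\exp\Big(-\int_0^T\langle b,\mathrm dW\rangle_U-\frac12\int_0^T\|b\|_U^2\dd t\Big),
\end{equation}
for every bounded measurable $\Phi$ on $C([0,T];H)$. If the integral is only a.s.\ finite, the law of $v$ is absolutely continuous with respect to that of $u(\cdot\,;v(0))$, with relative entropy at most $\frac12\E\int_0^T\|b\|_U^2\dd t$.

\begin{lemma}\label{stab}
Assume {\rm(G1)} and let $u,v$ solve \eqref{NS} with data $u_0,v_0$. For a suitable $C$, the process
\[
\exp\Big(-C\int_0^t(1+\|u\|_V^2)\dd s\Big)\,|u(t)-v(t)|^2
\]
is a supermartingale. For all $T,z>0$,
\begin{equation}\label{stab1}
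\PP\Big(\sup_{t\le T}|u(t)-v(t)|>e^z|u_0-v_0|\Big)\le\frac{C_T(1+|u_0|^2)}z .
\end{equation}
\end{lemma}

\begin{proof}
Let $w=u-v$. The first claim follows from It\^o's formula, (G1) and the bound $|\langle B(w,u),w\rangle|\le\nu\|w\|_V^2+C\|u\|_V^2|w|^2$. On the event in \eqref{stab1}, either $C\int_0^T(1+\|u\|_V^2)\dd s>z$, or the supermartingale exceeds $e^z$ times its initial value. We bound the first probability by Markov's inequality. The second is at most $e^{-z}\le1/z$.
\end{proof}

The proof of the next result is given in Appendix \ref{app:B}.

\begin{proposition}\label{irr}
Assume {\rm(G1)} and {\rm(G3)}. For all $t,R>0$ and every non-empty open set $O\subset H$,
\[
\inf_{|u_0|\le R}P_t(u_0,O)>0 .
\]
\end{proposition}

We also record how the nonlinearity generates new modes.

\begin{lemma}\label{modes}
Let $Z_0$ be saturating. If $(k,l)$ is admissible, then $e_{\pm(k+l)}$ are linear combinations of the four fields $\tB(e_{\pm k},e_{\pm l})$, with coefficients bounded by a constant depending only on $Z_0$. Moreover every $k\in\mathbb Z^2_*$ belongs to $Z_n$ for some $n\le C|k|$.
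\end{lemma}

\begin{proof}
For the complex fields $E_k=|k|^{-1}k^\perp e^{ik\cdot x}$, taking the curl gives
\[
\tB(E_k,E_l)=i\,\frac{(k^\perp\cdot l)(|l|^2-|k|^2)}{|k|\,|l|\,|k+l|}\,E_{k+l}.
\]
The modulus of the coefficient is bounded below on admissible pairs, which proves the first claim.

Fix linearly independent $l_1,l_2\in Z_0$. For large $|k|$ there is $l\in\{\pm l_1,\pm l_2\}$ with $|k-l|\le|k|-c$. If $l$ is not parallel to $k$, the step $k-l\to k$ is admissible. Otherwise let $l'\in\{l_1,l_2\}$ be independent of $l$; then the steps $k-l\to k-l+l'\to k+l'\to k$ are admissible. So $k$ is reached in $O(|k|)$ steps from a fixed finite set, and that set lies in some $Z_n$.
\end{proof}

\section{Control estimates for the linearized equation}\label{sec:control}

In this section Assumption \ref{ass} is in force. We show that, with probability at least $5/8$, the equation linearized along a solution starting near a point of $\cO$ can be steered to within $\delta$ of zero at a cost polynomial in $1/\delta$. Subsection \ref{ss:rough} isolates the one property of the noise that is needed. The remaining arguments are deterministic.

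\subsection{The local setting}

Write $E=H_Z$, $\Pi=\Pi_Z$ and $\Pi^\perp=I-\Pi$. Fix $u_*\in\cO$. By (G1) and (G4) there is $r_0>0$ such that the closed ball $\mathbb B$ of centre $u_*$ and radius $3r_0$ lies in $\cO$, and $G(u)G(u)^*\ge c\Pi$ on $\mathbb B$. Hence $\hat g(u)=G(u)^*(G(u)G(u)^*|_E)^{-1}$ is bounded and continuous on $\mathbb B$, and $G(u)\hat g(u)$ is the identity of $E$. By path continuity and \eqref{stab1} we can fix $T\in(0,1]$ and an open ball $\cO_0$ centred at $u_*$ such that
\begin{equation}\label{stay}
\PP\Big(\sup_{t\le T}|u(t;u_0)-u_*|\le r_0\Big)\ge\frac34\qquad\text{for all }u_0\in\cO_0 .
\end{equation}
From now on constants may depend on $\nu,f,G,\mathbb B$ and $T$. Put
\[
F(u)=\Pi^\perp\big(f-\nu Au-B(u,u)\big),\qquad F'(u)w=-\Pi^\perp\big(\nu Aw+\tB(u,w)\big).
\]
For $t\le T$, let $\cK_t$ be the set of paths $u\in\cX_t$ with values in $\mathbb B$ that satisfy $\frac{\mathrm d}{\mathrm dt}\Pi^\perp u=F(u)$. A solution of \eqref{NS} has this property as long as it stays in $\mathbb B$, even if a drift with values in $E$ is added.

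Given $u\in\cK_t$ and data $(\rho_0,h,\psi)\in\Pi^\perp H\times C([0,t];E)\times L^2(0,t;V^*)$, consider
\begin{equation}\label{lin}
\dot\rho=F'(u)(h+\rho)+\Pi^\perp\psi,\qquad\rho(0)=\rho_0 .
\end{equation}
For a polynomial vector field $Y$ on the smooth elements of $H$, define the brackets
\[
S_kY(u)=Y'(u)e_k\quad(k\in Z),\qquad S_0Y(u)=Y'(u)F(u)-F'(u)Y(u).
\]
We grade them by giving $S_k$ weight one and $S_0$ weight two. That is, $\cY_{-1}=\emptyset$, $\cY_0=\{e_k:k\in Z\}$ and
\[
\cY_j=\{S_kY:\ k\in Z,\ Y\in\cY_{j-1}\}\cup\{S_0Y:\ Y\in\cY_{j-2}\}.
\]
We say that the elements of $\cY_j$ have \emph{level} $j$. They have degree at most $j/2$ in $u$. The following estimates are proved in Appendix \ref{app:A}.

\begin{lemma}\label{apriori}
There is $C$ such that for all $t\le T$ and $u,v\in\cK_t$:
\begin{itemize}
\item[(i)] the solution of \eqref{lin} satisfies $\|\rho\|_{\cX_t}\le C(|\rho_0|+\|h\|_\infty+\|\psi\|_{L^2(0,t;V^*)})$;
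\item[(ii)] $\|u-v\|_{\cX_t}\le C(|u(0)-v(0)|+\|\Pi(u-v)\|_\infty)$;
\item[(iii)] if $t=T$, then on $[T/2,T]$ we have $\|u\|_{H^s}\le e^{C(1+s^2)}$ for all $s\ge0$, and $|Y(u)|\le e^{C(1+j^2)}$ for all $j\ge0$ and $Y\in\cY_j$.
\end{itemize}
\end{lemma}

\subsection{Roughness of the forced modes}\label{ss:rough}

The interval of generation $0$ is $[T/2,T]$. Each interval of generation $k$ is divided into four equal closed intervals of generation $k+1$, its children. If $I$ has generation $k$ we put $r_I=2^{-k}$, so that $|I|=r_I^2T/2$. A \emph{chain} is a sequence $I_0\supset I_1\supset\dots\supset I_k$ in which $I_l$ has generation $l$.

\begin{definition}
Let $x\in C([T/2,T];E)$ and $K\ge2$. An interval $I$, with $r=r_I$, is \emph{$K$-good} if $\osc_Ix\le Kr$ and
\begin{equation}\label{good}
r^2|p_0|+r|p_1|+r^2\|p_2\|\le K\osc_{s\in I}\big[p_0s+\langle p_1,x_s-x_t\rangle+\langle p_2(x_s-x_t),x_s-x_t\rangle\big]
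\end{equation}
for all $t\in I$, $p_0\in\R$, $p_1\in E$ and symmetric $p_2\in L(E)$. The path $x$ is \emph{$K$-rough} if every chain $I_0\supset\dots\supset I_k$ contains at least $k/2-K$ intervals that are $K$-good.
\end{definition}

Even a Brownian path has intervals that are not $K$-good, however large $K$ is. This is why we ask for only half of the scales.

\begin{lemma}\label{rough}
Let $x$ be an $E$-valued It\^o process whose drift is bounded by $C_0$ and whose diffusion matrix lies between $C_0^{-1}I$ and $C_0I$. There is $K$, depending only on $C_0$, $T$ and $\dim E$, such that $x$ is $K$-rough with probability at least $7/8$.
\end{lemma}

\begin{proof}
\emph{Step 1: one interval.} For an interval $J$ with left endpoint $t_J$, put $z^J_s=(x(t_J+s|J|)-x(t_J))/r_J$ for $s\in[0,1]$. Let $\mathcal M$ be the set of laws of processes $z=\Gamma+M$ starting at $0$, where $\Gamma$ is adapted and $C_1$-Lipschitz, and $M$ is a continuous martingale with $C_1^{-1}I\le\mathrm d\langle M\rangle/\mathrm ds\le C_1I$. For a suitable $C_1=C_1(C_0,T)$, the conditional law of $z^J$ given the past at time $t_J$ belongs to $\mathcal M$. The set $\mathcal M$ is weakly compact, because the triples $(\Gamma,M,\langle M\rangle)$ are tight and their defining properties pass to the limit. Also $\E e^{\osc z}\le C_2$ on $\mathcal M$.

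Consider the continuous functional
\[
\kappa(z)=\min\Big\{\osc_{s\in[0,1]}\big[p_0s+\langle p_1,z_s\rangle+\langle p_2z_s,z_s\rangle\big]:\ |p_0|+|p_1|+\|p_2\|=1\Big\}.
\]
We claim that $\kappa>0$ a.s.\ under each law in $\mathcal M$. Along a suitable sequence of partitions, the mutual variations of the coordinates of $z$ and of their pairwise products converge a.s. By bilinearity, a.s.\ and for all $(p_0,p_1,p_2)$ simultaneously, the function in square brackets has quadratic variation at least $C_1^{-1}\int_0^1|p_1+2p_2z_s|^2\dd s$. If that function is constant, then $p_1+2p_2z\equiv0$. Taking $s=0$ gives $p_1=0$, and taking quadratic variations again gives $p_2=0$. Then $p_0=0$ as well, which proves the claim.

By compactness and the portmanteau theorem there is $\kappa_0>0$ such that $\{\kappa\le\kappa_0\}$ has probability at most $2^{-16}$ under every law in $\mathcal M$.

\emph{Step 2: one chain.} Fix a chain $I_0\supset\dots\supset I_k$ with $k\ge1$, and put $\omega_J=r_J^{-1}\osc_Jx$. The interval $I_k$ and the siblings of $I_1,\dots,I_k$ form a partition $\mathcal P$ of $I_0$ into $3k+1$ intervals. Since oscillation is subadditive,
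\[
\sum_{l=0}^k\omega_{I_l}\le\sum_{J\in\mathcal P}\omega_J\sum_{l:\,I_l\supset J}\frac{r_J}{r_{I_l}}\le2\sum_{J\in\mathcal P}\omega_J .
\]
Conditioning successively in time gives $\E\exp\sum_{J\in\mathcal P}\omega_J\le C_2^{3k+1}$. So for a large constant $K_1$ we have $\sum_{J\in\mathcal P}\omega_J\le K_1k$ outside an event of probability $8^{-k}$. In that case at most $k/4$ indices $l$ have $\omega_{I_l}>8K_1$.

For $l<k$ fix a child $J_l\ne I_{l+1}$ of $I_l$. These intervals do not overlap. By successive conditioning, the probability that $\kappa(z^{J_l})\le\kappa_0$ for at least $k/4$ indices is at most $2^k2^{-16k/4}=8^{-k}$.

Suppose that $\omega_{I_l}\le8K_1$ and $\kappa(z^{J_l})>\kappa_0$. Then $I_l$ is $K$-good for some $K$ depending only on $K_1,\kappa_0,T$. Indeed, \eqref{good} holds for $t=t_{J_l}$ by the definition of $\kappa$. Moving $t$ within $I_l$ changes $p_1$ by at most $16K_1r_{I_l}\|p_2\|$ and leaves $p_0,p_2$ unchanged. Hence, with probability at least $1-2\cdot8^{-k}$, the chain contains at least $k/2$ good intervals.

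\emph{Step 3: all chains.} There are $4^k$ chains ending in generation $k$, and $\sum_{k\ge5}2\cdot4^k8^{-k}=1/8$. For $k\le4$ nothing is required, since $K\ge2$.
\end{proof}

Let $u_0\in\cO_0$ and let $\tau$ be the first time at which $u=u(\cdot\,;u_0)$ reaches $\partial\mathbb B$. The process $\Pi u(t\wedge\tau)+G(u_*)(W(t)-W(t\wedge\tau))$ satisfies the hypotheses of Lemma \ref{rough}, uniformly in $u_0$. Together with \eqref{stay} this gives a constant $K$, fixed from now on, such that
\begin{equation}\label{58}
\PP\Big(\sup_{t\le T}|u(t)-u_*|\le r_0\ \text{ and }\ \Pi u\text{ is $K$-rough}\Big)\ge\frac58\qquad\text{for all }u_0\in\cO_0 .
\end{equation}

\subsection{A multiscale lemma of Norris type}

Let $u\in\cK_T$, $x=\Pi u$ and $y=\Pi^\perp u$. Let $\mathsf J_{s,t}$ be the solution operator of $\dot w=F'(u)w$ on $H$. It is bounded by a constant, by Lemma \ref{apriori}(i) with constant $h$. Given $\xi_T\in H$, the function $\xi(t)=\mathsf J_{t,T}^*\xi_T$ is the solution in $\cX_T$ of the adjoint equation $-\dot\xi=F'(u)^*\xi$. We set
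\[
\varphi_Y(t)=\langle\xi(t),Y(u(t))\rangle,\qquad\mathfrak o=\sup_{T/2\le t\le T}|\Pi\xi(t)| .
\]

\begin{proposition}\label{norris}
There is $C$ with the following property. If $u\in\cK_T$, the path $\Pi u$ is $K$-rough and $|\xi_T|=1$, then for all $n\ge1$, $j\le n$, $Y\in\cY_j$ and $t\in[T/2,T]$,
\[
|\varphi_Y(t)|\le e^{Cn^2}\mathfrak o+e^{-n^2}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: an exact expansion.} The operators $S_k$, $k\in Z$, commute. In multi-index notation, Taylor's formula reads $Y(\cdot+z)=\sum_\alpha z^\alpha S^\alpha Y/\alpha!$ for $z\in E$. By Lemma \ref{apriori}(iii), $y$ is continuously differentiable on $[T/2,T]$ with values in every Sobolev space. For fixed $s$, the derivative of $\tau\mapsto\langle\xi(\tau),Y(y_\tau+x_s)\rangle$ is
\[
\big\langle\xi(\tau),\,Y'(u_\tau+z)F(u_\tau)-F'(u_\tau)Y(u_\tau+z)\big\rangle,\qquad z=x_s-x_\tau .
\]
Integrating from $t$ to $s$, we obtain for $s,t\in[T/2,T]$
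\begin{equation}\label{taylor}
\varphi_Y(s)=\sum_\alpha\frac{(x_s-x_t)^\alpha}{\alpha!}\varphi_{S^\alpha Y}(t)+\sum_\alpha\int_t^s\frac{(x_s-x_\tau)^\alpha}{\alpha!}\varphi_{S_0S^\alpha Y}(\tau)\dd\tau .
\end{equation}
If $Y$ has level at most $j$, only $|\alpha|\le j/2$ contributes, so all fields in \eqref{taylor} have level at most $2j+2$.

\emph{Step 2: one good interval.} Put $a_j(I)=\max_{Y\in\cY_j}\sup_I|\varphi_Y|$ and $b_j(I)=r_I^ja_j(I)$, with $b_{-1}=0$. We claim that there is $C_1\ge1$, \emph{independent of $j$}, such that on every $K$-good interval
\begin{equation}\label{three}
b_j\le C_1\max\{b_{j-1},\,b_{j-2},\,\bar b_j\},\qquad\bar b_j=\max_{j<l\le2j+2}b_l,\qquad j\ge1 .
\end{equation}
Let $s,t\in I$ and $r=r_I$. If $Y$ has level $i$, a term of level $l$ in \eqref{taylor} is bounded by $K^{|\alpha|}r^{-i}b_l/\alpha!$. Since $\sum_\alpha K^{|\alpha|}/\alpha!=e^{K\dim E}$, the terms of level greater than $j$ add up to $O(r^{-i}\bar b_j)$, uniformly in $j$. Write $\Delta=x_s-x_t$. For $Y$ of level $j$, $j-1$ and $j-2$ respectively, we get
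\begin{align*}
\varphi_Y(s)-\varphi_Y(t)&=O(r^{-j}\bar b_j),\\
\varphi_Y(s)-\varphi_Y(t)&=\sum_{k\in Z}\varphi_{S_kY}(t)\Delta_k+O(r^{1-j}\bar b_j),\\
\varphi_Y(s)-\varphi_Y(t)&=\sum_{1\le|\alpha|\le2}\varphi_{S^\alpha Y}(t)\frac{\Delta^\alpha}{\alpha!}+\varphi_{S_0Y}(t)(s-t)+O(r^{2-j}\bar b_j).
\end{align*}
In the third line we applied the first to $S_0Y$. By \eqref{good}, the second line gives $r^j|\varphi_{S_kY}(t)|\le C(b_{j-1}+\bar b_j)$, and the third gives $r^j|\varphi_{S_0Y}(t)|\le C(b_{j-2}+\bar b_j)$. This proves \eqref{three}.

\emph{Step 3: the dominant level.} Let $\Lambda=2C_1$ and fix an integer $q$ with $2^q>\Lambda^3$. Define
\[
c_j(I)=\Lambda^jb_j(I),\qquad M(I)=\max_{0\le j\le4n+2}c_j(I),
\]
and let $j(I)$ be the largest index attaining the maximum. Suppose that $M(I)>0$ and that $j=j(I)$ satisfies $1\le j\le2n$. We choose a subinterval $I'$ as follows.

If $I$ is not $K$-good, let $I'$ be a child containing a point where $a_j(I)$ is attained. Then $c_j(I')=2^{-j}M(I)$, while $c_l(I')\le2^{-l}M(I)$ for all $l\le 4n+2$. Hence
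\[
j(I')\le j(I),\qquad M(I')\ge2^{-2n}M(I).
\]

If $I$ is $K$-good, note that $\bar b_j\le b_j/\Lambda$. So \eqref{three} gives $i\in\{j-1,j-2\}$ with $b_j\le C_1b_i$, and therefore $c_i(I)\ge\Lambda^{-3}M(I)$. Let $I'\subset I$ be $q$ generations below $I$ and contain a point where $a_i(I)$ is attained. For $j\le l\le4n+2$,
\[
c_i(I')\ge2^{-q(j-1)}\Lambda^{-3}M(I)>2^{-qj}M(I)\ge c_l(I').
\]
Hence
\[
j(I')<j(I),\qquad M(I')\ge2^{-2nq}M(I).
\]

\emph{Step 4: descent.} Let $Y,t$ be as in the statement. We may assume $|\varphi_Y(t)|>e^{-n^2}$. Take an interval $I\ni t$ of generation $k_0=C_2n$, where $C_2$ is a large integer. Then $M(I)\ge(\Lambda r_I)^n|\varphi_Y(t)|$. If $C_2$ is large enough, Lemma \ref{apriori}(iii) gives, for $2n<l\le4n+2$,
\[
c_l(I)\le(\Lambda r_I)^{2n}e^{Cn^2}<(\Lambda r_I)^ne^{-n^2}.
\]
Thus $j(I)\le2n$. We repeat Step 3 until the dominant level is $0$.

The second alternative of Step 3 occurs at most $2n$ times. Therefore, at any stage, the chain ending at the current interval contains at most $k_0+2nq+1$ good intervals. By roughness, the current generation $k$ satisfies $k/2-K\le k_0+2nq+1$. So the procedure stops at an interval $I^*$ of generation $k\le Cn$, with $j(I^*)=0$. At most a factor $2^{-2n}$ is lost per generation, and so
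\[
\mathfrak o\ge a_0(I^*)=M(I^*)\ge2^{-2nk}(\Lambda2^{-k_0})^n|\varphi_Y(t)|\ge e^{-Cn^2}|\varphi_Y(t)| .\qedhere
\]
\end{proof}

\subsection{The control estimate}

Fix a unit vector $w_0\in H$. For $u\in\cK_T$ and $h\in C([0,T];E)$, let $\rho$ solve \eqref{lin} with data $(\Pi^\perp w_0,h,0)$, and define the residual
\[
\Res(u,h)=|h(T)+\rho(T)| .
\]
By \eqref{B} and Lemma \ref{apriori}(i),(ii), for $u,v\in\cK_T$,
\begin{equation}\label{reslip}
\begin{aligned}
|\Res(u,h)-\Res(u,h')|&\le C_R\|h-h'\|_\infty,\\
|\Res(u,h)-\Res(v,h)|&\le C(1+\|h\|_\infty)\|u-v\|_\infty .
\end{aligned}
\end{equation}
The passage from Proposition \ref{norris} to a polynomial cost is as in \cite{LLL}.

\begin{proposition}\label{control}
There are $m\ge1$ and $\delta_0>0$, independent of $w_0$, with the following property. If $\delta\le\delta_0$, $u\in\cK_T$ and $\Pi u$ is $K$-rough, then $\Res(u,h)\le\delta$ for some $h$ in
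\[
\mathcal H_\delta=\{h:[0,T]\to E\ :\ h(0)=\Pi w_0,\ \operatorname{Lip}h\le\delta^{-m}\}.
\]
\end{proposition}

\begin{proof}
We have $S_lS_0e_k=\Pi^\perp\tB(e_l,e_k)$ for $l\in Z$. Each $e_k$ either lies in $\cY_0$ or satisfies $\Pi^\perp e_k=e_k$. By Lemma \ref{modes} and induction, the constant field $e_k$ is therefore a linear combination of fields of level at most $C|k|$, with coefficients whose absolute values sum to at most $C^{|k|}$.

Let $|\xi_T|=1$, let $N\ge\max_{k\in Z}|k|$ be an integer, and let $\Pi_{\le N}$ project onto the modes $|k|\le N$. Proposition \ref{norris}, with $n$ a fixed multiple of $N$, gives
\[
\sup_{[T/2,T]}|\Pi_{\le N}\xi|\le e^{CN^2}\mathfrak o+Ce^{-N^2/2}.
\]
On $[T/2,T]$ the field $u$ is bounded in $L^\infty$, so $-\frac{\mathrm d}{\mathrm dt}|\xi|^2+\nu\|\Pi^\perp\xi\|_V^2\le C|\xi|^2$. Also $\|\Pi^\perp\xi\|_V^2\ge N^2(|\xi|^2-|\Pi_{\le N}\xi|^2)$. Gronwall's lemma yields
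\[
|\xi(0)|\le C|\xi(T/2)|\le e^{CN^2}\mathfrak o+Ce^{-cN^2}.
\]
The function $\Pi\xi$ is bounded and Lipschitz on $[T/2,T]$, with uniform constants, so $\mathfrak o^2\le C\int_0^T|\Pi\xi|\dd t$. By Young's inequality, $|\xi(0)|\le e^{CN^2}\int_0^T|\Pi\xi|\dd t+Ce^{-cN^2}$. Take the least $N$ for which the last term is at most $\delta$. Then $N^2\le C\log(1/\delta)$, and by homogeneity
\begin{equation}\label{obs}
|\xi(0)|\le\delta^{-m}\int_0^T|\Pi\xi(t)|\dd t+\delta|\xi_T|\qquad\text{for all }\xi_T\in H .
\end{equation}
As a function of $\xi_T$, the right-hand side is the support function of the convex, weakly compact set
\[
\Big\{\int_0^T\mathsf J_{t,T}a(t)\dd t+w\ :\ a\in L^\infty(0,T;E),\ \|a\|_\infty\le\delta^{-m},\ |w|\le\delta\Big\}.
\]
Since $|\langle\mathsf J_{0,T}w_0,\xi_T\rangle|\le|\xi(0)|$, the Hahn--Banach theorem shows that $-\mathsf J_{0,T}w_0$ belongs to this set. With the corresponding $a$, put $h(t)=\Pi w_0+\int_0^ta\dd s$. Then $h(T)+\rho(T)=\mathsf J_{0,T}w_0+\int_0^T\mathsf J_{t,T}a(t)\dd t$ has norm at most $\delta$.
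\end{proof}

\section{Ergodic results}\label{sec:erg}

We first turn Proposition \ref{control} into a coupling. Subsections \ref{ss:uniq} and \ref{ss:mix} then prove Theorem \ref{main}, using only this coupling, Proposition \ref{irr} and second moment bounds. The last two subsections prove Proposition \ref{sharp} and Theorem \ref{domain}.

\subsection{The coupling}

We measure closeness by $X(u,v)=\log(1/|u-v|)\in(-\infty,\infty]$.

\begin{proposition}\label{coupling}
There are $\theta,C_*,X_*>0$ and a Markov kernel $\mathbf P$ on $H\times H$ with the following properties. Let $(u',v')$ have law $\mathbf P((u_0,v_0),\cdot)$, and put $X=X(u_0,v_0)$ and $X'=X(u',v')$. Then $u'$ and $v'$ have laws $P_T(u_0,\cdot)$ and $P_T(v_0,\cdot)$, and $X'=\infty$ if $X=\infty$. If $X_*\le X<\infty$, then
\begin{align}
\PP\big(X'<(1-\eta)X\big)&\le\frac{C_*(1+|u_0|^2)}{\eta X}&&\text{for all }\eta\in(0,1],\label{c1}\\
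\PP\big(X'\ge(1+\theta)X\big)&\ge\frac12&&\text{if }u_0\in\cO_0 .\label{c2}
\end{align}
\end{proposition}

\begin{proof}
Unless $u_0\in\cO_0$ and $X_*\le X<\infty$, we drive both solutions by the same Wiener process; then \eqref{c1} is \eqref{stab1} with $z=\eta X$. So let $u_0\in\cO_0$ and $v_0=u_0+\eps w_0$, with $|w_0|=1$ and $\eps=e^{-X}$ small. With $m$ from Proposition \ref{control}, set
\[
\delta=\eps^{1/(10m+20)},\qquad\lambda=\delta^{-3m-5},\qquad\beta=\delta^{-m-3}.
\]
Let $h_1,\dots,h_J\in\mathcal H_\delta$ be a $\delta$-net of $\mathcal H_\delta$ for $\|\cdot\|_\infty$. By the usual entropy bound for Lipschitz functions we can take
\begin{equation}\label{net}
\log J\le C\delta^{-m-1}.
\end{equation}

\emph{Step 1: the nudged equations.} Let $u=u(\cdot\,;u_0)$ and $v^0=u(\cdot\,;v_0)$. For $1\le j\le J$, let $v^j$ solve
\[
\mathrm dv^j+[\nu Av^j+B(v^j,v^j)]\dd t=f\dd t+G(v^j)\dd W-\lambda z^j\mathbf 1_{t\le\tau_j}\dd t,\qquad v^j(0)=v_0 .
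\]
Here $z^j=\Pi(v^j-u)-\eps h_j$, so $z^j(0)=0$. The time $\tau_j$ is the minimum of $T$, the first time at which $|z^j|=\eps\delta$, and the first time at which $u$ or $v^j$ reaches $\partial\mathbb B$. Both $u$ and $v^j$ belong to $\cK_{\tau_j}$, so Lemma \ref{apriori}(ii) gives
\begin{equation}\label{close}
\|v^j-u\|_{\cX_{\tau_j}}\le C\eps\delta^{-m}.
\end{equation}
The maps $G$ and $u\mapsto\Pi(\nu Au+B(u,u))$ are Lipschitz on $\mathbb B$. Hence, up to time $\tau_j$,
\[
\mathrm dz^j=(-\lambda z^j+b)\dd t+\sigma\dd W,\qquad|b|+\|\sigma\|_{HS}\le\varsigma:=C\eps\delta^{-m}.
\]
The drift of $|z^j|^2$ is at most $-\lambda|z^j|^2+2\varsigma^2$. Put $\Upsilon=\lambda|z^j|^2/(4\varsigma^2)$. By It\^o's formula the drift of $e^\Upsilon$ is at most $\frac\lambda2e^\Upsilon(1-\Upsilon)\le\frac\lambda2$. Thus $\E e^{\Upsilon(\tau_j)}\le1+\lambda$, and
\[
\PP\big(|z^j(\tau_j)|=\eps\delta\big)\le(1+\lambda)\exp(-c\delta^{-m-3}).
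\]

Let $\cE_j$ be the density in \eqref{girs} for the shift $-\lambda\hat g(v^j)z^j\mathbf 1_{t\le\tau_j}$, and let $\cE_0=1$. The shift is bounded by $C\lambda\eps=C\delta^{7m+15}$. The exponential martingale inequality gives $\PP(\cE_j<e^{-\delta})\le\exp(-c\delta^{-m-3})$. Define
\[
\Omega_*=\big\{\|v^0-u\|_\infty\le\eps^{1/2}\big\}\cap\bigcap_{j=1}^J\big\{|z^j(\tau_j)|<\eps\delta,\ \cE_j\ge e^{-\delta}\big\}.
\]
By \eqref{stab1}, \eqref{net} and a union bound, $\PP(\Omega_*^c)\le C/X$.

\emph{Step 2: the selection rule.} By \eqref{reslip}, $\Res(\cdot,h_j)$ is $C\delta^{-m}$-Lipschitz on $\cK_T$ for $\|\cdot\|_\infty$. Extend it to a non-negative function $R_j$ on $C([0,T];H)$ with the same Lipschitz constant. For $w\in C([0,T];H)$ put
\[
\ell_0(w)=(C_R+3)\delta,\qquad\ell_j(w)=R_j(w)+(\|w-u_*\|_\infty-r_0)_+\quad(j\ge1),
\]
and
\[
\chi_j(w)=\frac{e^{-\beta\ell_j(w)}}{\sum_{i=0}^Je^{-\beta\ell_i(w)}},\qquad\cJ(w)=\Big\{0\le j\le J:\ \ell_j(w)\le\min_i\ell_i(w)+\delta\Big\}.
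\]
The $\chi_j$ sum to one, and each $\log\chi_j$ is $C\beta\delta^{-m}$-Lipschitz. Since $\eps^{1/2}=\delta^{5m+10}$, for small $\eps$ we have
\begin{gather}
\chi_j(w')\ge e^{-\delta}\chi_j(w)\qquad\text{if }\|w-w'\|_\infty\le\eps^{1/2},\label{w1}\\
\sum_{j\notin\cJ(w)}\chi_j(w)\le(J+1)e^{-\beta\delta}\le\delta .\label{w2}
\end{gather}
Suppose that $\|u-u_*\|_\infty\le r_0$ and that $\Pi u$ is $K$-rough. Proposition \ref{control} and \eqref{reslip} give $j\ge1$ with $\ell_j(u)\le(C_R+1)\delta$, and so $0\notin\cJ(u)$. By \eqref{58},
\begin{equation}\label{w3}
\PP\big(0\notin\cJ(u)\big)\ge5/8 .
\end{equation}

\emph{Step 3: a selected nudged solution ends close to $u$.} Work on $\Omega_*$ and let $j\in\cJ(u)$ with $j\ge1$. Then $\ell_j(u)\le(C_R+4)\delta$, so $\|u-u_*\|_\infty\le2r_0$. By \eqref{close}, $v^j$ does not reach $\partial\mathbb B$ by time $\tau_j$. Hence $\tau_j=T$, $\|v^j-u\|_\infty\le\eps^{1/2}$ and $\Res(u,h_j)\le C\delta$.

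Let $w=v^j-u$, and let $\rho$ solve \eqref{lin} with data $(\Pi^\perp w_0,h_j,0)$. Then $\Pi^\perp w-\eps\rho$ solves \eqref{lin} with data $(0,z^j,-B(w,w))$. By Lemma \ref{apriori}(i), \eqref{B} and \eqref{close},
\begin{equation}\label{gain}
|v^j(T)-u(T)|\le\eps\Res(u,h_j)+C\eps\delta+C\eps^2\delta^{-2m}\le C\eps\delta\le\eps^{1+\theta},\qquad\theta=\frac1{20m+40}.
\end{equation}

\emph{Step 4: the marginals.} Define a measure on $H\times H$ by
\[
\pi_0(\Gamma)=e^{-2\delta}\,\E\Big[\mathbf 1_{\Omega_*}\sum_{j\in\cJ(u)}\chi_j(u)\,\mathbf 1_\Gamma\big(u(T),v^j(T)\big)\Big].
\]
Its first marginal is at most $P_T(u_0,\cdot)$. On $\Omega_*$, Step 3 and \eqref{w1} give $e^{-2\delta}\chi_j(u)\le\cE_j\chi_j(v^j)$ for every $j\in\cJ(u)$, including $j=0$. We apply \eqref{girs} \emph{separately for each $j$} and obtain, for Borel $\Gamma\subset H$,
\[
\pi_0(H\times\Gamma)\le\sum_{j=0}^J\E\big[\cE_j\chi_j(v^j)\mathbf 1_\Gamma(v^j(T))\big]=\sum_{j=0}^J\E\big[\chi_j(v^0)\mathbf 1_\Gamma(v^0(T))\big]=P_T(v_0,\Gamma).
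\]
Adding the normalized product of the two marginal defects completes $\pi_0$ to a coupling $\pi\ge\pi_0$. By \eqref{w2}, the added mass is at most $3\delta+\PP(\Omega_*^c)\le C/X$.

By \eqref{gain}, the event $\{X'<(1-\eta)X\}$ is charged only by the added mass and by the term $j=0$. So \eqref{c1} follows from \eqref{stab1}. By \eqref{w2}, \eqref{w3} and \eqref{gain},
\[
\pi\big(X'\ge(1+\theta)X\big)\ge e^{-2\delta}(1-\delta)\big(\tfrac58-C/X\big)\ge\tfrac12
\]
if $X_*$ is large.

It remains to choose $\pi$ measurably. Over the pairs $(u_0,v_0)$ considered, the triples $(u_0,v_0,\pi)$ for which $\pi$ is a coupling satisfying \eqref{c1} and \eqref{c2} form a relatively closed set. Its sections are non-empty and compact, so it has a Borel selection \cite[Theorem 18.18]{Ke}.
\end{proof}

\subsection{Uniqueness of the invariant measure}\label{ss:uniq}

\begin{proof}[Proof of Theorem \ref{main}\,a)]
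If there are two invariant measures, then the kernel $P_T$ has two distinct ergodic invariant measures $\mu,\mu'$. Both have full support by Proposition \ref{irr}. Fix a bounded Lipschitz function $\varphi$ with $\mu(\varphi)\ne\mu'(\varphi)$.

Let $(u_n)$ be the stationary chain with kernel $P_T$ and law $\mu$, and put $\psi(u)=\log(1+|u|^2)$. The second moment bound gives $\E e^{\psi(u_1)-\psi(u_0)}\le C$, so $\psi(u_1)-\psi(u_0)$ has an integrable positive part. By Birkhoff's theorem, $(\psi(u_n)-\psi(u_0))/n$ converges a.s.\ in $[-\infty,\infty)$. By stationarity it tends to $0$ in probability, so the limit is $0$. We can therefore fix a deterministic $u_0$ such that the chain started at $u_0$ satisfies a.s.
\begin{equation}\label{generic}
\frac1n\sum_{i<n}\varphi(u_i)\to\mu(\varphi),\qquad\frac1n\sum_{i<n}\mathbf 1_{\cO_0}(u_i)\to\mu(\cO_0)=:4\alpha>0,\qquad\frac{\psi(u_n)}n\to0 .
\end{equation}
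Choose $\eta\in(0,1)$ and $\gamma>0$ with $(1-\eta)(1+\theta)^\alpha=e^{2\gamma}$.

Given $v_0\ne u_0$, let $(u_n,v_n)$ be the chain with kernel $\mathbf P$, and put $X_n=X(u_n,v_n)$. Let $\zeta_n$ be the indicator of
\[
\{u_n\in\cO_0\}\cap\big(\{X_n<X_*\}\cup\{X_{n+1}\ge(1+\theta)X_n\}\big).
\]
By \eqref{c2}, the conditional mean of $\zeta_n$ given the past up to time $n$ is at least $\frac12\mathbf 1_{\cO_0}(u_n)$. By \eqref{generic} and Azuma's inequality there is $Q$, \emph{independent of $v_0$}, such that the event
\[
\Gamma=\Big\{\sum_{i<n}\zeta_i\ge\alpha n-Q\ \text{ and }\ 1+|u_n|^2\le Qe^{\gamma n}\ \text{ for all }n\ge0\Big\}
\]
has probability at least $3/4$.

Let $\sigma=\inf\{n:X_{n+1}<(1-\eta)X_n\}$ and $x_n=X_0(1+\theta)^{-Q}e^{2\gamma n}$. Take $v_0$ so close to $u_0$ that $x_0\ge X_*$. On $\Gamma$, induction gives
\[
X_n\ge X_0(1-\eta)^n(1+\theta)^{\sum_{i<n}\zeta_i}\ge x_n\ge X_*\qquad\text{for }n\le\sigma .
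\]
Hence, by \eqref{c1},
\[
\PP(\Gamma,\ \sigma<\infty)\le\sum_{n\ge0}\PP\big(X_n\ge x_n,\ 1+|u_n|^2\le Qe^{\gamma n},\ X_{n+1}<(1-\eta)X_n\big)\le\sum_{n\ge0}\frac{C_*Qe^{\gamma n}}{\eta x_n}.
\]
The sum is at most $1/4$ when $X_0$ is large. So $\PP(|u_n-v_n|\to0)\ge1/2$ for all $v_0$ in a neighbourhood of $u_0$. Since $\mu'$ has full support, this neighbourhood contains a point $v_0$ from which $n^{-1}\sum_{i<n}\varphi(v_i)\to\mu'(\varphi)$ a.s. Together with \eqref{generic} this gives $\mu(\varphi)=\mu'(\varphi)$, a contradiction.
\end{proof}

\subsection{Existence and exponential mixing}\label{ss:mix}

The argument is of weak Harris type \cite{HMS}, with a logarithmic distance as in \cite{LLL}.

\begin{proof}[Proof of Theorem \ref{main}\,b)]
Since $\tilde K^2<2\nu\lambda_1$, It\^o's formula and the Poincar\'e inequality give $\frac{\mathrm d}{\mathrm dt}\E|u|^2+c\,\E\|u\|_V^2\le C$. The Krylov--Bogoliubov argument then yields an invariant measure $\mu$ with finite second moment, as in \cite{FG,FZ}.

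Write $S=|u|^2+|v|^2$ and $X=X(u,v)$. Double primes denote the same quantities evaluated at a coupling of $P_{2T}(u,\cdot)$ and $P_{2T}(v,\cdot)$. There are $a\in(0,1/2)$ and $b>0$ such that $\E S''\le(1-2a)S+b$ for every coupling. With $R^2=b/a$ we get
\begin{equation}\label{lyap}
\E S''\le S+b\quad\text{always},\qquad\E S''\le(1-a)S\quad\text{if }S\ge R^2 .
\end{equation}
Let $p=\inf_{|u|\le R}P_T(u,\cO_0)>0$. For constants $Q,\Lambda\ge1$ chosen below, define
\[
d(u,v)=\min\Big\{1,\Big(\frac{\Lambda(Q+S)}X\Big)^{1/2}\Big\}\quad\text{if }X>0,\qquad d(u,v)=1\quad\text{if }X\le0 .
\]

\emph{Step 1: the case $0<d<1$.} Here $X>\Lambda$. We use the coupling $\mathbf P^2$. Let $\eta\le1/2$ and $\Lambda\ge2X_*$, and put $\Gamma=\{X''\ge(1-\eta)X\}$. Applying \eqref{c1} twice, with $\eta/2$, gives
\[
\PP(\Gamma^c)\le\frac{C(1+|u|^2)}{\eta X}\le\frac{Cd^2}{\eta\Lambda}.
\]
If $S\le R^2$ and $\eta\Lambda$ is large, \eqref{c1} in the first step and \eqref{c2} in the second give
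\[
\PP\big(X''\ge(1+\theta)(1-\eta)X\big)\ge\frac12\Big(p-\frac{C_*(1+R^2)}{\eta\Lambda}\Big)\ge\frac p4 .
\]
By the Cauchy--Schwarz inequality and \eqref{lyap},
\[
\E d''\le\PP(\Gamma^c)+\big(\Lambda(Q+\E S'')\big)^{1/2}\big(\E[\mathbf 1_\Gamma/X'']\big)^{1/2}\le\Big[\frac C{\eta\Lambda}+\Big(\frac\vartheta{1-\eta}\Big)^{1/2}\Big]d,
\]
where
\[
\vartheta=\max\Big\{1-\frac{aR^2}{Q+R^2},\ \Big(1+\frac bQ\Big)\Big(1-\frac{p\,\theta}{4(1+\theta)}\Big)\Big\}.
\]
The two entries correspond to $S\ge R^2$ and $S\le R^2$. We choose $Q$ so large that $\vartheta<1$, then $\eta$ small, then $\Lambda$ large. This gives $\E d''\le\kappa_1d$ with $\kappa_1<1$.

\emph{Step 2: the case $d=1$ and $S\le R^2$.} Take a ball so small that $d\le1/2$ for any two of its points, and use independent solutions. By Proposition \ref{irr}, both end in this ball with probability bounded below. So $\E d''\le\kappa_1d$ here too, after increasing $\kappa_1<1$.

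\emph{Step 3: conclusion.} Fix $Q'\ge1$ with $\kappa_1(1+b/Q')<1$, and put $\tilde d=(d\,(Q'+S))^{1/2}$. Then $(\E\tilde d'')^2\le\E d''\,(Q'+\E S'')$. In the cases of Steps 1 and 2 this is at most $\kappa_1(1+b/Q')\tilde d^2$. If $d=1$ and $S\ge R^2$, it is at most $(1-aR^2/(Q'+R^2))\tilde d^2$ for any coupling. So there is $\kappa<1$ such that every pair $(u,v)$ has a coupling with $\E\tilde d''\le\kappa\tilde d$.

We have $\min\{1,|u-v|\}\le\tilde d(u,v)\le C(1+|u|+|v|)$. If $\sup|\varphi|+\operatorname{Lip}\varphi\le1$, induction on $n$ gives
\[
|P_{2Tn}\varphi(u)-P_{2Tn}\varphi(v)|\le2\kappa^n\tilde d(u,v).
\]
Integrating in $v$ against $\mu$ yields $|P_{2Tn}\varphi(u)-\mu(\varphi)|\le C\kappa^n(1+|u|)$. For $t=2Tn+s$ with $0\le s<2T$, we apply $P_s$ and use $\E|u(s;u_0)|\le C(1+|u_0|)$.
\end{proof}

\subsection{Sharpness of the threshold}

\begin{proof}[Proof of Proposition \ref{sharp}]
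Let $Z=\{\pm(1,0),\pm(0,1),\pm(1,1)\}$. Write $\bar u$ for the projection of $u$ onto the four modes with $|k|=1$, and let $\mathsf R$ be a skew-adjoint isometry of their span. Take
\[
G(u)\dd W=\sum_{k\in Z}e_k\dd\beta_k+\tilde K\,\mathsf R\bar u\dd\beta_0 .
\]
Conditions (G1)--(G4) hold with $Z_0=Z$ and $\cO=H$. By the argument of Appendix \ref{app:A}, solutions are smooth in space for $t>0$. Consider
\[
\Theta(u)=2|u|^2-\|u\|_V^2=\sum_k(2-|k|^2)\langle u,e_k\rangle^2 .
\]
The nonlinearity conserves $\Theta$, and viscosity acting on the modes with $|k|^2\ge2$ does not decrease it. For $t\ge1$, It\^o's formula gives
\[
\Theta(u(t))\ge\Theta(u(1))+4(t-1)+(\tilde K^2-2\nu)\int_1^t|\bar u|^2\dd s+M_t ,
\]
where $M$ is a continuous local martingale with $\langle M\rangle_t=4\int_1^t|\bar u|^2\dd s$. For every $c>0$ the process $M+c\langle M\rangle$ is a.s.\ bounded below. Hence $2|u(t)|^2\ge\Theta(u(t))\to\infty$ a.s., for every initial condition. This excludes an invariant measure.
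\end{proof}

\subsection{Bounded domains}

\begin{proof}[Proof of Theorem \ref{domain}]
It suffices to prove the conclusions of Propositions \ref{irr} and \ref{coupling}, with $T=1$ and $\cO_0$ the open unit ball. As in \cite[Section 4]{FZ}, we use the inequality $\|w\|_V^2+\lambda_N|\Pi_Nw|^2\ge\lambda_N|w|^2$.

For irreducibility, let $w\in O$ be a finite combination of eigenfunctions. Let $v$ solve \eqref{NS} from $u_0$ with the additional drift $\nu\lambda_N\Pi_N(w-v)$. It\^o's formula gives
\[
\frac{\mathrm d}{\mathrm dt}\E|v-w|^2\le-(\nu\lambda_N-C_w)\,\E|v-w|^2+C_w ,
\]
with $C_w$ independent of $N$. So for large $N$ we have $\PP(v(t)\in O)\ge1/2$ for all $|u_0|\le R$. The entropy of the law of $v(t)$ relative to $P_t(u_0,\cdot)$ is bounded uniformly for $|u_0|\le R$. It is also at least $\frac12\log(1/P_t(u_0,O))-\log2$. Hence $P_t(u_0,O)$ is bounded below.

For the coupling, let $u_0\in\cO_0$ and let $|u_0-v_0|=\eps=e^{-X}$ be small. Let $N$ be the largest index with $\lambda_N\le c_1X$, where $c_1$ is small. Since $\lambda_n$ is comparable to $n$, we have $\lambda_N\ge c_2X$. Let $v$ start at $v_0$, with the additional drift $\nu\lambda_N\Pi_N(u-v)$ acting until the first time $\tau$ at which $|u-v|=\eps^{1/2}$. The process
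\[
\exp\Big(\nu\lambda_Nt-C\int_0^t(1+\|u\|_V^2)\dd s\Big)|u(t)-v(t)|^2 ,
\]
stopped at $\tau$, is a supermartingale. Put $\theta=\min\{1,\nu c_2\}/4$. As in Lemma \ref{stab}, outside an event of probability $C/X$ we have $|u(t)-v(t)|\le e^{-\nu\lambda_Nt/2}\eps^{1-\theta}$ for $t\le\tau\wedge1$. In that case $\tau>1$ and $|u(1)-v(1)|\le\eps^{1+\theta}$.

If $c_1$ is small, the Girsanov shift is at most $C\lambda_Ne^{C\lambda_N}\eps^{1/2}\le\eps^{1/4}$. By Pinsker's inequality, the law of $v(1)$ is within $\eps^{1/4}$ of $P_1(v_0,\cdot)$ in total variation. Gluing with a maximal coupling gives a coupling for which $\PP(X'\ge(1+\theta)X)\ge1-C/X$. This implies \eqref{c1} and \eqref{c2}. The other pairs $(u_0,v_0)$, and measurability, are treated as in Proposition \ref{coupling}.
\end{proof}

\section{Final remarks}\label{sec:final}

For the noises considered here, the balance between viscosity and noise intensity matters for the existence of an invariant measure but not for its uniqueness. The rate of mixing is exponential for bounded, sublinear and linear growth alike. A coupling that contracts by a fixed factor in unit time is undone by large excursions of $\int\|u\|_V^2\dd t$, and polynomial bounds on these excursions are the source of the polynomial Foias--Prodi estimates in \cite{FZ}. In Proposition \ref{coupling} the contraction improves as the solutions approach each other, and a first moment of this integral is enough.

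Theorem \ref{main} does not contain the theorem of \cite{FZ}, which holds in a bounded domain and needs no condition like (G4). We use (G4) to ensure that, near one point, the unforced modes are a deterministic function of the forced ones. Without it the It\^o--Stratonovich correction enters the brackets, and we do not know whether (G1) and (G3) alone imply uniqueness. We use the torus for Lemma \ref{modes} and for the high order bounds in Lemma \ref{apriori}(iii). We have not treated existence in the critical case $\tilde K^2=2\nu\lambda_1$, nor convergence to the invariant measure when $\tilde K^2\ge2\nu\lambda_1$.

\appendix

\section{A priori estimates}\label{app:A}

\begin{proof}[Proof of Lemma \ref{apriori}]
Write $x=\Pi u$ and $y=\Pi^\perp u$. Given $x$ and $y(0)$, the equation $\dot y=F(x+y)$ has a unique solution in $\cX_t$, so the computations below can be justified by Galerkin approximation. Since $E$ is finite-dimensional and $u$ takes values in $\mathbb B$,
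\[
\frac12\frac{\mathrm d}{\mathrm dt}|y|^2+\nu\|y\|_V^2=\langle B(u,u),x\rangle+\langle f,y\rangle\le C .
\]
Hence $\|u\|_{\cX_t}\le C$, and $\int_0^t\|u\|_{L^4}^4\le C$ by \eqref{B}.

(i) By \eqref{B} and Young's inequality,
\[
\frac{\mathrm d}{\mathrm dt}|\rho|^2+\nu\|\rho\|_V^2\le C\|u\|_{L^4}^4|\rho|^2+C\|u\|_{L^4}^2|h|^2+C\|\psi\|_{V^*}^2 .
\]
Gronwall's lemma gives the claim. Only the bound on $\|u\|_{\cX_t}$ was used.

(ii) Since $F(u)-F(v)=F'(\frac{u+v}2)(u-v)$, this follows from the estimate in (i), applied along $(u+v)/2$.

(iii) The identity $\langle B(u,u),Au\rangle=0$ gives
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|y\|_V^2+\nu|Ay|^2=\langle B(u,u),Ax\rangle+\langle Af,y\rangle\le C .
\]
Together with $\int_0^T\|y\|_V^2\le C$, this bounds $\|u\|_V$ on $[T/8,T]$. Thus $B(u,u)$ is bounded in $H^{-1/4}$ there, and Duhamel's formula bounds $\|u\|_{H^{3/2}}$ on $[T/4,T]$.

For $s=\frac32,2,\frac52,\dots$ put $t_s=(\frac12-2^{1-2s})T$ and $N_s=1+\sup_{[t_s,T]}\|u\|_{H^s}$. From $|k+l|^s\le2^s(|k|^s+|l|^s)$ we get
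\[
\|B(u,u)\|_{H^{s-1}}\le C2^s\|u\|_{H^s}\|u\|_{H^{3/2}} .
\]
The operator $e^{-\nu\tau A}$ maps $H^s$ and $H^{s-1}$ into $H^{s+1/2}$ with norms at most $C\tau^{-1/4}$ and $C\tau^{-3/4}$, uniformly in $s$. Also $\|x\|_{H^s}\le C^s$. Duhamel's formula for $y$, started at $t_s$, gives $N_{s+1/2}\le C^s(N_s+\|f\|_{H^s})$. By (F) and iteration, $N_s\le e^{C(1+s^2)}$.

Now let $Y\in\cY_j$. By induction, $Y(u)$ is a signed sum of at most $(Cj+C)^j$ monomials. Each is built from $p\le j+1$ arguments, equal to $u$, $\Pi^\perp f$ or some $e_k$ with $k\in Z$, by at most $j$ applications of $\nu\Pi^\perp A$ and $\Pi^\perp B$. Recall that $B(e_k,e_l)$ is a combination of the fields $e_{\pm k\pm l}$ with coefficients $O(|l|)$. So a monomial evaluated at $e_{k_1},\dots,e_{k_p}$ has norm at most
\[
\Big(C\sum_i|k_i|\Big)^{2j}\le(Cj+C)^{2j}\sum_i|k_i|^{2j}.
\]
Expand each argument $w$ in the basis, and use $\sum_k|k|^s|\langle w,e_k\rangle|\le C\|w\|_{H^{s+2}}$. In each resulting term one argument is measured in $H^{2j+2}$ and the others in $H^2$. Hence $|Y(u)|\le(Cj+C)^{Cj+C}e^{C(1+j^2)}\le e^{C'(1+j^2)}$ on $[T/2,T]$.
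\end{proof}

\section{Proof of Proposition \ref{irr}}\label{app:B}

We follow the scaling method of \cite{AS,GHM}. A noise of linear growth does not disappear in the scaling limit: it leaves a Gaussian term, and the convergence holds only in the weak topology. We therefore begin with a continuity property for that topology.

\begin{lemma}\label{weak}
If $w_n\to w$ weakly in $H$ and $t>0$, then $|u(t;w_n)-u(t;w)|\to0$ in probability. In particular, $P_t(\cdot,O)$ is weakly sequentially lower semicontinuous for every open $O\subset H$.
\end{lemma}

\begin{proof}
Put $u_n=u(\cdot\,;w_n)$, $u=u(\cdot\,;w)$ and $r=u_n-u$. Let $\Lambda=1+L_G^2/\nu$ and $N^2=\langle(A+\Lambda)^{-1}r,r\rangle$. In It\^o's formula for $N^2$, the viscous term equals $-2\nu(|r|^2-\Lambda N^2)$ and the It\^o correction is at most $\nu|r|^2$. The nonlinear term is at most
\[
C(\|u\|_{L^4}+\|u_n\|_{L^4})\,|r|\,\|\nabla(A+\Lambda)^{-1}r\|_{L^4}\le C(\|u\|_{L^4}+\|u_n\|_{L^4})\,|r|^{3/2}N^{1/2}.
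\]
With $\Gamma_n(s)=C\int_0^s(1+\|u\|_{L^4}^4+\|u_n\|_{L^4}^4)$, Young's inequality gives
\[
\E\int_0^te^{-\Gamma_n}|r|^2\dd s\le CN(0)^2\to0 .
\]
The variables $\Gamma_n(t)$ are bounded in probability, so $\int_0^t|r|^2\dd s\to0$ in probability. Let $M_n\le|r|^2$ be the supermartingale of Lemma \ref{stab}; its exponential weight depends only on $u$. Since $M_n\wedge1$ is a supermartingale,
\[
t\,\E[M_n(t)\wedge1]\le\E\int_0^t(|r|^2\wedge1)\dd s\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{irr}]
Let $\cR_t(u)$ be the closure of $\bigcup_{0\le s<t}\operatorname{supp}P_s(u,\cdot)$, and let $\cR(u)=\bigcap_{t>0}\cR_t(u)$. By the Feller property,
\begin{equation}\label{trans}
w\in\cR_t(u)\quad\Longrightarrow\quad\cR_s(w)\subset\cR_{t+s}(u).
\end{equation}

\emph{Step 1: weak limits.} Suppose that $w_n\in\cR_{t_n}(u)$, $t_n\to0$ and $w_n\to w$ weakly. Then $w\in\cR(u)$. Indeed, let $O$ be an open neighbourhood of $w$. For all small $s>0$ we have $P_s(w,O)>0$, and so $P_s(w_n,O)>0$ for large $n$ by Lemma \ref{weak}. By \eqref{trans}, $O$ meets $\cR_{3s}(u)$.

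\emph{Step 2: removing a Gaussian term.} For small $\tau>0$, let $w_\tau$ be random with $w_\tau\in\cR_{2\tau}(u)$ a.s., and let $\gamma_\tau$ be centred Gaussian. Suppose that $\E|w_\tau|^2+\E|\gamma_\tau|^2\le C$, and that each Fourier coefficient of $w_\tau-\gamma_\tau$ converges in probability, as $\tau\to0$, to that of some fixed $\bar w\in H$. We claim that $\bar w\in\cR(u)$.

The embedding $H\subset V^*$ is compact. So, along a subsequence, $w_\tau$ converges in law in $V^*$ to $\bar w+\gamma$, where $\gamma$ is a centred Gaussian vector in $H$. Fix $\varrho>0$ and let $\mathsf B$ be the closed ball in $H$ of centre $\bar w$ and radius $\varrho$. Then $p=\PP(|\gamma|\le\varrho)>0$. Choose $R'$ with $\PP(|w_\tau|>R')\le p/2$ for all $\tau$. For each $n$, the event
\[
\{\operatorname{dist}_{V^*}(w_\tau,\mathsf B)<1/n,\ |w_\tau|\le R'\}
\]
has positive probability for arbitrarily small $\tau$. By weak compactness and Step 1, $\cR(u)$ meets $\mathsf B$. The claim follows because $\cR(u)$ is closed.

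\emph{Step 3: saturation.} Let $\mathcal T$ be the set of trigonometric polynomials $\zeta\in H$ such that $u+\R\zeta\subset\cR(u)$ for all $u$. By \eqref{trans} it is a vector space.

Let $\zeta\in H_{Z_0}$, and let $v$ solve \eqref{NS} from $u$ with the additional drift $\zeta/\tau$. Since $g$ is locally bounded and $v$ is continuous, (G3) and Girsanov's theorem give $v(\tau)\in\cR_{2\tau}(u)$ a.s. The energy estimate gives $\sup_{t\le\tau}\E|v|^2\le C$, and each coefficient of $v(\tau)$ tends to that of $u+\zeta$ in probability. By Step 2 with $\gamma_\tau=0$, we get $H_{Z_0}\subset\mathcal T$.

Next let $\zeta\in\mathcal T$, and put $\zeta_\tau=\tau^{-1/2}\zeta$ and $w(t)=u(t;u+\zeta_\tau)-\zeta_\tau$. By \eqref{trans}, $w(\tau)\in\cR_{2\tau}(u)$ a.s. The process $w$ starts at $u$ and solves
\[
\mathrm dw=\big[f-\nu Aw-B(w,w)-\tau^{-1/2}\big(\nu A\zeta+\tB(\zeta,w)\big)-\tau^{-1}B(\zeta,\zeta)\big]\dd t+G(\zeta_\tau+w)\dd W .
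\]
It follows that $\frac{\mathrm d}{\mathrm dt}\E|w|^2\le C\tau^{-1}(1+\E|w|^2)$, so $\sup_{t\le\tau}\E|w|^2\le C$. The Gaussian vector $\gamma_\tau=G(\zeta_\tau)W(\tau)$ satisfies $\E|\gamma_\tau|^2=\tau\|G(\zeta_\tau)\|_{HS}^2\le C$. By (G1), each coefficient of $w(\tau)-u+B(\zeta,\zeta)-\gamma_\tau$ is $O(\tau^{1/2})$ in $L^1(\Omega)$. Step 2 gives $u-B(\zeta,\zeta)\in\cR(u)$.

If $e_k,e_l\in\mathcal T$, we apply this to $\zeta=e_k+se_l$, for which $B(\zeta,\zeta)=s\tB(e_k,e_l)$. Since $s\in\R$ is arbitrary, $\tB(e_k,e_l)\in\mathcal T$. By Lemma \ref{modes}, $\mathcal T$ contains every $e_k$. Hence $\cR(u)=H$ for all $u$.

\emph{Step 4: fixed times and uniformity.} By path continuity and \eqref{stab1}, there are a non-empty open set $O'\subset O$ and $s_0>0$ such that $P_s(w,O)>0$ for all $w\in O'$ and $s\le s_0$. Let $0<t\le s_0$ and $u\in H$. By Step 3, $P_s(u,O')>0$ for some $s<t$, and so $P_t(u,O)>0$. The Markov property extends this to all $t>0$. By Lemma \ref{weak}, the infimum of $P_t(\cdot,O)$ over the weakly compact ball $\{|u|\le R\}$ is attained, and it is therefore positive.
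\end{proof}

\end{document}
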